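\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainclly}[maintheorem]{Corollary}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\inte}{\operatorname{Int}}
\newcommand{\Diff}{\operatorname{Diff}}

\title{Failure of Zeeman's tolerance stability conjecture
for diffeomorphisms on $n$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A diffeomorphism is {\em tolerance stable} if small perturbations change
its set of orbits only slightly in the Hausdorff metric. Zeeman
conjectured that this property is generic. We disprove the conjecture on
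every closed manifold of dimension at least three and in every $C^r$
topology, $1\leq r\leq\infty$. The counterexamples form an open set of
Axiom A diffeomorphisms without cycles. We also show that a $C^1$ generic
transitive diffeomorphism is tolerance stable only when it is Anosov, and
that on surfaces the conjecture holds among Axiom A diffeomorphisms
without cycles.
\end{abstract}

\section{Introduction}

This paper answers Zeeman's tolerance stability conjecture in the
negative. On every closed $n$-manifold, $n\geq 3$, we exhibit an open set
of diffeomorphisms containing no tolerance stable element. We then show
that the failure is widespread: among $C^1$ generic diffeomorphisms with
finitely many homoclinic classes, only hyperbolic ones can be tolerance
stable. A last result shows that our counterexample has the lowest
possible dimension.

We begin with the definitions and the history of the problem. Let $M$ be a
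closed connected Riemannian $n$-manifold and let $\Diff^r(M)$,
$1\leq r\leq\infty$, be its space of $C^r$ diffeomorphisms with the $C^r$
topology. A property is {\em generic} in an open set if it holds on a
countable intersection of open-dense subsets of that set. We write
$B(E,\epsilon)$ for the open $\epsilon$-neighborhood of $E\subseteq M$.
Two sets are {\em $\epsilon$-close} if each lies in the
$\epsilon$-neighborhood of the other. An {\em orbit} of $f$ is a set
$O(x)=\{f^j(x):j\in\Z\}$.

Two diffeomorphisms are {\em $\epsilon$-orbit equivalent} if every orbit
of either one is $\epsilon$-close to some orbit of the other. We call $f$
{\em tolerance stable in $\Diff^r(M)$} if, for every $\epsilon>0$, all
diffeomorphisms sufficiently $C^r$ close to $f$ are $\epsilon$-orbit
equivalent to $f$.

The {\em index} $u(\Lambda)$ of a transitive hyperbolic set $\Lambda$ is
the dimension of its unstable bundle. We put
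$W^u(\Lambda)=\cup_{x\in\Lambda}W^u(x)$, define $W^s(\Lambda)$ likewise,
and denote by $\Lambda_g$ the continuation of $\Lambda$ for a nearby map
$g$. A {\em heterodimensional cycle} is a pair $\Lambda,\Sigma$ of
transitive hyperbolic sets of different indices such that $W^u(\Lambda)$
meets $W^s(\Sigma)$ and $W^u(\Sigma)$ meets $W^s(\Lambda)$. The
{\em homoclinic class} of a hyperbolic periodic orbit is the closure of
the union of the periodic orbits homoclinically related to it. Recall that
$f$ is {\em Axiom A without cycles} exactly when its chain recurrent set
is hyperbolic, and that this condition is $C^1$ open.

Structural stability is not dense \cite{Sm66}, and Zeeman proposed
tolerance stability as a substitute. His conjecture, recorded by Takens
\cite{Ta71}, reads as follows for diffeomorphisms.

\medskip
\noindent{\bf Tolerance stability conjecture.}
{\em A generic element of $\Diff^r(M)$ is tolerance stable.}
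\medskip

White \cite{Wh73} showed that $\Diff^r(M)$ cannot be replaced here by an
arbitrary space of homeomorphisms. For the space of all homeomorphisms the
statement is true, by Odani \cite{Od90} in dimension at most three and by
Mazur \cite{Ma03} in general. Takens \cite{Ta71,Ta75} proved weaker forms
of the conjecture. He also showed that it would follow if, generically,
every sufficiently accurate pseudo-orbit were close to an orbit.
Crovisier \cite{Cr06} proved this $C^1$ generically with finite orbit
segments in place of orbits, and derived a criterion for the conjecture.

The closest earlier work is by Osipov \cite{Os11}. Using nonhyperbolic
skew products, he found a $C^1$ open set in which the condition on
pseudo-orbits fails. His obstruction, like ours, comes from two saddles of
different indices. That condition is a sufficient one, and we know of no
earlier disproof of the conjecture itself in any $C^r$ topology.

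\begin{maintheorem}\label{thm-main}
If $n\geq 3$, there is a nonempty open set
$\mathcal U\subseteq\Diff^1(M)$ of Axiom A diffeomorphisms without cycles
such that, for every $1\leq r\leq\infty$, no element of
$\mathcal U\cap\Diff^r(M)$ is tolerance stable in $\Diff^r(M)$.
\end{maintheorem}

The construction rests on an idea used by Carballo and Morales
\cite{CM03}. They place a dynamical system on a normally expanding
submanifold. Its sinks become saddles of the ambient system, and their
properties inside the submanifold survive perturbation because the
submanifold does. We do this with a Plykin attractor. It becomes a saddle
set, so orbits can leave it, but its stable set is still two-dimensional,
so a saddle of smaller index can be robustly connected to it. Robust
nontransverse intersections of this kind go back to Abraham and Smale
\cite{AS70}, and Plykin attractors in normally expanding discs appear in
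\cite{As08,BLY13}.

The same obstruction arises from cycles.

\begin{maintheorem}\label{thm-cycle}
A generic diffeomorphism in $\Diff^1(M)$ that has a heterodimensional
cycle is not tolerance stable.
\end{maintheorem}

Zeeman's notion was meant to reach beyond hyperbolicity. The next
corollary shows that in several natural classes it does not. In its last
item, genericity and tolerance stability refer to the space of volume
preserving diffeomorphisms.

\begin{mainclly}\label{cll}
In the $C^1$ topology:
\begin{enumerate}
\item a generic diffeomorphism that has finitely many homoclinic classes
and is tolerance stable is Axiom A without cycles;
\item a generic transitive diffeomorphism is tolerance stable if and only
if it is Anosov;
\item if $n\geq3$, a generic volume preserving diffeomorphism is tolerance
stable if and only if it is Anosov.
\end{enumerate}
\end{mainclly}

Finally, Theorem \ref{thm-main} has no analogue in dimension two.

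\begin{maintheorem}\label{thm-surf}
If $n=2$ and $1\leq r\leq\infty$, a generic Axiom A diffeomorphism without
cycles is tolerance stable in $\Diff^r(M)$.
\end{maintheorem}

We do not settle the conjecture for surface diffeomorphisms that are not
Axiom A.

\section{Proof of Theorem \ref{thm-main}}

We first isolate a configuration that rules out tolerance stability, and
then construct an open set where it occurs. We use freely the stable
manifold theorem, the shadowing lemma and the persistence of hyperbolic
sets \cite{Sh87}. We also use the Kupka--Smale theorem: generically in
$\Diff^r(M)$, all periodic orbits are hyperbolic and their invariant
manifolds are transverse.

A {\em ramp} for $f$ consists of hyperbolic periodic orbits $P,Q$ and
transitive hyperbolic sets $\Lambda,\Sigma$ such that:
\begin{itemize}
\item[(R1)] $u(P)=u(\Lambda)<u(\Sigma)=u(Q)$;
\item[(R2)] there is a point $w\in W^u(\Lambda)\cap W^s(\Sigma)$;
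\item[(R3)] either $\Lambda=P$, or $P\cap\Lambda=\emptyset$ and $W^u(P)$
meets $W^s(\Lambda)$ transversely at some point $a$;
\item[(R4)] either $\Sigma=Q$, or $Q\cap\Sigma=\emptyset$ and
$W^u(\Sigma)$ meets $W^s(Q)$ transversely at some point $b$.
\end{itemize}
The same sets in the reverse order form a ramp for $f^{-1}$.

\begin{prop}\label{prop-ramp}
If $f\in\Diff^r(M)$ has a ramp, then $f$ is not tolerance stable in
$\Diff^r(M)$.
\end{prop}

Fix a ramp and define
\[
K_1=P\cup O(a)\cup\Lambda,\qquad K_2=\Sigma\cup O(b)\cup Q,\qquad
K=K_1\cup O(w)\cup K_2 .
\]
Here $O(a)$ is omitted if $\Lambda=P$, and $O(b)$ is omitted if
$\Sigma=Q$. By transversality, $K_1$ and $K_2$ are compact hyperbolic
sets. Their unstable bundles have different dimensions, so they are
disjoint. Since $w$ tends to $K_1$ in the past and to $K_2$ in the future,
it belongs to neither. Thus $K$ is compact and invariant, and $w$ is an
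isolated point of $K$.

We say that an orbit {\em $\epsilon$-climbs} if it is contained in
$B(K,\epsilon)$ and meets both $B(P,\epsilon)$ and $B(Q,\epsilon)$. The
next two lemmas show that climbing orbits are exceptional, and yet can be
created by arbitrarily small perturbations.

\begin{lemma}\label{lem-ends}
There are $\epsilon_0>0$ and a $C^1$ neighborhood $\mathcal U_0$ of $f$
such that every $\epsilon_0$-climbing orbit of any $g\in\mathcal U_0$ is
contained in $W^u(P_g)\cap W^s(Q_g)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to deal with $W^u(P_g)$. Take $\delta>0$ such
that, for $g$ close to $f$, every point whose negative $g$-orbit stays in
$B(P,\delta)$ belongs to $W^u(P_g)$.

Put $c=a$ if $\Lambda\neq P$, and $c=w$ otherwise. For $j_0$ large, the
set
\[
T=P\cup\{f^{-j}(c):j\geq j_0\}
\]
is contained in $B(P,\delta/2)$, and $f^{-1}(T)\subseteq T$. No part of
$K$ other than the negative orbit of $c$ accumulates on $P$, so $T$ and
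$K\setminus T$ are both compact. Let $\rho>0$ be the distance between
them. Choose $\epsilon_0<\min\{\delta,\rho\}/2$ and $\mathcal U_0$ so
small that
\[
g^{-1}(B(T,\epsilon_0))\subseteq B(T,\rho/2)
\quad\text{for all } g\in\mathcal U_0 .
\]

Suppose that $z\in B(T,\epsilon_0)$ and $g^{-1}(z)\in B(K,\epsilon_0)$.
The distance from $g^{-1}(z)$ to $K\setminus T$ exceeds
$\rho/2>\epsilon_0$, and hence $g^{-1}(z)\in B(T,\epsilon_0)$. An
$\epsilon_0$-climbing orbit has a point in
$B(P,\epsilon_0)\subseteq B(T,\epsilon_0)$. By induction, the negative
orbit of that point stays in $B(T,\epsilon_0)\subseteq B(P,\delta)$. The
lemma follows.
\end{proof}

\begin{lemma}\label{lem-connect}
For every $\epsilon>0$, there are diffeomorphisms arbitrarily $C^r$ close
to $f$ that have an $\epsilon$-climbing orbit.
\end{lemma}

\begin{proof}
Fix a small closed ball $V$ centered at $w$ with $V\cap K=\{w\}$.

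\begin{claim}
There are points $w_k^-\to w$ such that $\{f^{-j}(w_k^-):j\geq1\}$ is
contained in $B(K,\epsilon)\setminus V$ and meets $B(P,\epsilon)$.
\end{claim}

\begin{proof}
If $\Lambda=P$, take $w_k^-=w$. Otherwise, let $\widetilde K$ be the
maximal invariant set in a small compact neighborhood of $K_1$. It is
hyperbolic. For small $\eta>0$, the local unstable manifolds
\[
W^u_\eta(y)=\{z:d(f^{-j}(z),f^{-j}(y))\leq\eta\text{ for all }j\geq0\}
\]
are discs depending continuously on $y\in\widetilde K$. Fix such an $\eta$
with $2\eta<\min\{\epsilon,d(V,K_1)\}$. By (R2), there are $l\geq1$ and
$x\in\Lambda$ with $f^{-l}(w)\in W^u_{\eta/2}(x)$.

Consider pseudo-orbits in $K_1$ of the following form. They follow the
orbit of $a$ from time $-\infty$ until it is very close to $\Lambda$,
travel inside $\Lambda$ to $x$, and then follow the orbit of $x$. Since
$\Lambda$ is transitive, their jumps can be made arbitrarily small.
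Shadowing gives points $y_k\to x$ whose orbits lie in $B(K_1,1/k)$ and
whose negative orbits meet $B(P,2/k)$ at arbitrarily negative times. For
large $k$ we have $y_k\in\widetilde K$, so there are
$v_k\in W^u_\eta(y_k)$ with $v_k\to f^{-l}(w)$.

For large $k$, the negative orbit of $v_k$ lies in $B(K_1,2\eta)$ and
meets $B(P,2\eta)$. Put $w_k^-=f^l(v_k)$. For $1\leq j\leq l$ the points
$f^{-j}(w_k^-)$ converge to $f^{-j}(w)\in K\setminus V$. Discarding
finitely many $k$, we obtain the claim.
\end{proof}

The Claim applied to $f^{-1}$ gives points $w_k^+\to w$ such that
$\{f^j(w_k^+):j\geq1\}$ is contained in $B(K,\epsilon)\setminus V$ and
meets $B(Q,\epsilon)$. Take smooth diffeomorphisms $h_k$ supported in $V$
with $h_k(w_k^-)=w_k^+$ and $h_k\to\mathrm{id}$ in the $C^\infty$
topology. Then $g_k=h_k\circ f$ tends to $f$ in $\Diff^r(M)$, and the
$g_k$-orbit of $w_k^+$ is
\[
\{f^{-j}(w_k^-):j\geq1\}\cup\{f^j(w_k^+):j\geq0\}.
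\]
This orbit $\epsilon$-climbs when $k$ is large.
\end{proof}

{\flushleft{\bf Proof of Proposition \ref{prop-ramp}: }}
Let $\epsilon=\epsilon_0/3$ and suppose that $f$ is tolerance stable. Then
it has a $C^r$ neighborhood $\mathcal V\subseteq\mathcal U_0$ all of whose
elements are $\epsilon$-orbit equivalent to $f$. By Lemma
\ref{lem-connect}, some $g\in\mathcal V$ has an $\epsilon$-climbing orbit.
Hence $f$ has a $2\epsilon$-climbing orbit, and so every
$g'\in\mathcal V$ has a $3\epsilon$-climbing orbit. By Lemma
\ref{lem-ends}, $W^u(P_{g'})$ meets $W^s(Q_{g'})$ for every
$g'\in\mathcal V$. But
\[
\dim W^u(P_{g'})+\dim W^s(Q_{g'})=u(P)+n-u(Q)<n,
\]
so these manifolds are disjoint when $g'$ is Kupka--Smale. This is a
contradiction.
\qed
\bigskip

To make (R2) robust we use normal hyperbolicity. Let $N$ be a compact
embedded disc with $f(N)\subset\inte N$, the interior being taken in $N$.
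We call $N$ {\em normally expanding} if there is a continuous invariant
splitting $T_NM=TN\oplus E$ such that, at each point of $N$, the least
expansion of $Df$ on $E$ is greater than both $1$ and $\|Df|TN\|$.

\begin{thm}(\cite{Fe71,HPS77})\label{thm-nh}
If $N$ is normally expanding for $f$, then every $g$ that is $C^1$ close
to $f$ has a disc $N_g$ with $g(N_g)\subset\inte N_g$, and $N_g\to N$ in
the $C^1$ topology as $g\to f$.
\end{thm}

Let $D\subset\R^2$ be the closed unit disc. Plykin's construction
\cite{Pl74} gives a smooth diffeomorphism $\varphi$ of $\R^2$, with
$\varphi(z)=z/2$ for $|z|\geq1$, whose chain recurrent set is the union of
a transitive hyperbolic attractor $A$ of index one and finitely many
periodic sources. Every point other than these sources is attracted to
$A$.

The group of diffeomorphisms of $\R^2$ supported in $D$ is connected
\cite{Sm59}. So there is a smooth family of diffeomorphisms
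$\varphi_\tau$, $\tau\geq0$, all equal to $z/2$ for $|z|\geq 1$, such that
$\varphi_\tau=\varphi$ for $\tau\leq1/2$ and $\varphi_\tau(z)=z/2$ for all
$z$ when $\tau\geq1$. Fix $L>\max\{2,\sup\|D\varphi\|\}$ and put $m=n-2$.

\begin{lemma}\label{lem-example}
If $n\geq3$, there is $f\in\Diff^\infty(M)$, Axiom A without cycles, with
the following properties.
\begin{enumerate}
\item In some coordinates $(z,t)\in\R^2\times\R^m$ one has
$f(z,t)=(\varphi(z),Lt)$ near the disc $N=D\times\{0\}$. In particular,
$\Sigma=A\times\{0\}$ is a basic set of index $m+1$.
\item There is a fixed point $p$ of index $m$ such that $W^u(p)$ crosses
$N$ transversely at an interior point attracted to $\Sigma$.
\item There is a fixed point $q\notin\Sigma$ of index $m+1$ such that
$W^u(\Sigma)$ has a transverse intersection with $W^s(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Morse function on $M$ with distinct critical values. Its level sets
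just above the minimum are spheres. At three different such heights,
create a cancelling pair of critical points of indices $m$ and $m+1$
inside a tiny ball \cite[Lemma 8.2]{Mi65}. Call the new function $F$. Its
six new critical points satisfy
\[
F(q')<F(q)<F(s)<F(s')<F(p)<F(p'),
\]
where $q',s,p$ have index $m$ and $q,s',p'$ have index $m+1$. Between
consecutive pairs there remain intervals of heights on which the level
sets are still spheres.

Choose a smooth vector field that decreases $F$ off the critical points
and has a hyperbolic zero at each of them. We require it to be
$(-z\log2,\,t\log L)$ in Morse coordinates at $s$, and we require $W^s(s)$
to be transverse to $W^u(s')$. These two manifolds then share only
finitely many flow lines. Since $\dim W^s(s)=2$, the manifold $W^s(s)$
crosses every level between $F(s)$ and $F(p)$. Let $f_0$ be the time-one
map.

After rescaling the coordinates at $s$, we have
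\[
F=F(s)+\kappa(|z|^2-|t|^2),\qquad f_0(z,t)=(z/2,Lt)
\]
on as large a ball as we wish, with $\kappa>0$ as small as we wish. Let
$C=D\times\{|t|\leq1\}$. Define $f_1=f_0$ outside $C$ and
\[
f_1(z,t)=(\varphi_{|t|}(z),Lt)\quad\text{on } C .
\]
This is a smooth diffeomorphism and $f_1(C)=f_0(C)$. The band
$Z_0=\{|F-F(s)|\leq2\kappa L^2\}$ contains $C\cup f_0(C)$ in its interior,
and contains no critical point other than $s$.

Next choose bands $Z_i=\{a_i\leq F\leq b_i\}$, $i=1,2$, made of spherical
levels and disjoint from $Z_0$, with $Z_1$ between $q$ and $s$, and $Z_2$
between $s'$ and $p$. Take them so thin that
\begin{equation}\label{e-thin}
f_1(\{F\leq b_i\})\subset\{F<a_i\}.
\end{equation}
Their interiors are connected.

The interior of $Z_2$ contains a small $m$-disc of $W^u(p)$ and a small
$2$-disc $\Delta$ of $W^s(s)$, both taken for $f_0$. The interior of $Z_1$
contains a small arc of $W^s(q)$. It also contains a small $(m+1)$-disc of
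an unstable manifold of $\Sigma$ for $f_1$. Indeed, such a manifold is
connected and contains points with $t\neq0$, whose forward iterates pass
below the level $a_1$.

In both bands the two dimensions add up to $n$. Hence there is a smooth
diffeomorphism $h$, supported in $\inte Z_1\cup\inte Z_2$, which moves the
$m$-disc so that it crosses $\Delta$ transversely, and moves the
$(m+1)$-disc so that it crosses the arc transversely. Define
\[
f=h\circ f_1 .
\]

Property (1) is clear. By (\ref{e-thin}) an orbit meets each $Z_i$ at most
once. So the images under $h$ of the two discs lie in $W^u(p)$ and
$W^u(\Sigma)$ for $f$, while the arc still lies in $W^s(q)$. This gives
(3). The forward iterates of $\Delta$ eventually lie in $N$. Their points
are not periodic, so they are attracted to $\Sigma$. This gives (2).

It remains to find the chain recurrent set. By (\ref{e-thin}), we have
$F(f(x))<F(x)$ at every noncritical point $x\notin C$. Therefore $f$ maps
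$\{F\leq c\}$ into $\{F<c\}$ for every regular value $c$ with
$|c-F(s)|\geq2\kappa L^2$. It follows that each chain recurrence class is
either a critical point other than $s$ or a subset of $Z_0$.

Consider an orbit contained in $Z_0$. It meets $C$, for otherwise $F$
would decrease along it and it would converge to $s\in\inte C$. Let
$(z,t)\in C$ be one of its points. If $t\neq0$, forward iteration
multiplies $t$ by $L$ and keeps $|z|\leq1$, so the orbit leaves $Z_0$.
Thus $t=0$. If some backward iterate has $|z|>1$, further backward
iteration doubles $z$, and again the orbit leaves $Z_0$. Hence the orbit
lies in $N$.

The classes in $Z_0$ are therefore those of $\varphi$, multiplied by
$\{0\}$, and they are hyperbolic. So the chain recurrent set of $f$ is
hyperbolic, and the proof is complete.
\end{proof}

{\flushleft{\bf Proof of Theorem \ref{thm-main}: }}
Let $f$ be given by Lemma \ref{lem-example}. Choose a small compact
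neighborhood $U$ of $A$ with $\varphi(U)\subset\inte U$, and a small
$\eta>0$, so that $U\times\{|t|\leq\eta\}$ isolates $\Sigma$. Iterating
the point in (2), we may assume that $W^u(p)$ crosses $N$ transversely in
$\inte U\times\{0\}$.

By the choice of $L$, the disc $N$ is normally expanding. Let $g$ be $C^1$
close to $f$. Then $W^u(p_g)$ crosses the disc $N_g$ of Theorem
\ref{thm-nh} at a nearby point $w$. The part of $N_g$ lying over $U$ is
mapped into itself by $g$. Hence the positive orbit of $w$ stays in the
isolating neighborhood, and $w\in W^s(\Sigma_g)$. The transverse
intersection in (3) also persists.

Thus every $g$ in a $C^1$ neighborhood $\mathcal U$ of $f$ has a ramp,
with $P=\Lambda=\{p_g\}$, the set $\Sigma_g$, and $Q=\{q_g\}$. Shrinking
$\mathcal U$, we may assume that its elements are Axiom A without cycles.
Proposition \ref{prop-ramp} now gives the theorem.
\qed

\section{Proof of Theorem \ref{thm-cycle} and Corollary \ref{cll}}

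We use the following known generic properties.

\begin{thm}\label{thm-gen}
In the $C^1$ topology:
\begin{enumerate}
\item for a generic diffeomorphism, the chain recurrence class of every
periodic orbit equals its homoclinic class \cite{BC04};
\item a generic diffeomorphism with finitely many homoclinic classes
either is Axiom A without cycles or has a heterodimensional cycle
\cite{Ab03,BD08};
\item if $n\geq3$, a generic volume preserving diffeomorphism has $M$ as
its only homoclinic class \cite{BC04}, and either is Anosov or has a
heterodimensional cycle (see \cite[Section 2]{Cr14}).
\end{enumerate}
\end{thm}

{\flushleft{\bf Proof of Theorem \ref{thm-cycle}: }}
Let $f$ satisfy Theorem \ref{thm-gen}(1) and have a heterodimensional
cycle $\Lambda,\Sigma$ with $u(\Lambda)<u(\Sigma)$. The cycle is contained
in one chain recurrence class $H$, and (R2) holds.

By shadowing, there is a hyperbolic periodic orbit $O$ of index
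$u(\Lambda)$ so close to $\Lambda$ that $W^u(O)$ meets $W^s(\Lambda)$
transversely and $W^s(O)$ meets $W^u(\Lambda)$ transversely. Then
$O\subset H$, so $H$ is the homoclinic class of $O$.

Since $H\neq\Lambda$, some periodic orbit $P$ homoclinically related to
$O$ is not contained in $\Lambda$. By invariance,
$P\cap\Lambda=\emptyset$. We have $u(P)=u(\Lambda)$, and the inclination
lemma shows that $W^u(P)$ meets $W^s(\Lambda)$ transversely. This is (R3).
The same argument applied to $\Sigma$ gives an orbit $Q$ of index
$u(\Sigma)$ satisfying (R4). So $f$ has a ramp, and Proposition
\ref{prop-ramp} applies.
\qed
\bigskip

{\flushleft{\bf Proof of Corollary \ref{cll}: }}
Item (1) follows from Theorem \ref{thm-cycle} and Theorem
\ref{thm-gen}(2).

An Anosov diffeomorphism is conjugate to its perturbations by
homeomorphisms close to the identity, so it is tolerance stable.
Conversely, a generic transitive diffeomorphism has at most one homoclinic
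class, by Theorem \ref{thm-gen}(1). If it is tolerance stable, item (1)
shows that its chain recurrent set, which is $M$, is hyperbolic. This
proves (2).

For (3), Theorem \ref{thm-gen}(3) and the proof of Theorem
\ref{thm-cycle} give a ramp for every generic volume preserving
diffeomorphism that is not Anosov. The proof of Proposition
\ref{prop-ramp} remains valid in this class. Indeed, the maps $h_k$ of
Lemma \ref{lem-connect} can be taken as time-one maps of divergence-free
vector fields, and transversality of the invariant manifolds of hyperbolic
periodic orbits is generic among volume preserving maps \cite{Ro70}.
\qed

\section{Proof of Theorem \ref{thm-surf}}

In this section $M$ is a surface and $r$ is fixed. The proof combines a
Baire argument in the style of \cite{Ta71} with the fact that on a surface
every heteroclinic orbit between basic sets can be made transverse.

Fix a countable basis of open balls of $M$. For a finite family
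$\mathcal P$ of these balls, let
$\mathcal A_{\mathcal P}\subseteq\Diff^r(M)$ be the set of maps having an
orbit that is contained in $\cup_{B\in\mathcal P}\cl B$ and meets $\cl B$
for every $B\in\mathcal P$.

\begin{lemma}\label{lem-baire}
For a generic $f$ and every $\mathcal P$, either
$f\in\inte\mathcal A_{\mathcal P}$, or
$f\notin\mathcal A_{\mathcal P}\cup\cl(\inte\mathcal A_{\mathcal P})$.
\end{lemma}

\begin{proof}
Let $\mathcal A_{\mathcal P,k}$ be the set obtained by requiring in
addition that each $\cl B$ be met at a time in $[-k,k]$. It is closed,
because $M$ is compact, and
$\mathcal A_{\mathcal P}=\cup_k\mathcal A_{\mathcal P,k}$. The boundaries
of the closed sets $\mathcal A_{\mathcal P,k}$ and of the open sets
$\inte\mathcal A_{\mathcal P}$ form a countable family of closed nowhere
dense sets. Every $f$ outside their union has the stated property.
\end{proof}

\begin{lemma}\label{lem-transv}
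Let $g$ be Axiom A without cycles. If the closure of an orbit $O(x)$ of
$g$ is contained in $\cup_{B\in\mathcal P}B$, and $O(x)$ meets every
$B\in\mathcal P$, then $g\in\cl(\inte\mathcal A_{\mathcal P})$.
\end{lemma}

\begin{proof}
Take $\theta>0$ such that every set $\theta$-close to $O(x)$ is contained
in $\cup_{B\in\mathcal P}B$ and meets every $B\in\mathcal P$. If $x$ lies
in a basic set, the continuation of $O(x)$ is $\theta$-close to $O(x)$ for
all maps near $g$. Then $g\in\inte\mathcal A_{\mathcal P}$.

Otherwise $x\in W^u(x_1)\cap W^s(x_2)$ for points $x_1,x_2$ of basic sets.
Both manifolds have positive dimension, since $x\neq x_1,x_2$. Let $h$ be
a smooth diffeomorphism close to the identity that fixes $x$ and is
supported in a ball avoiding the basic sets and $O(x)\setminus\{x\}$. Then
$O(x)$ is an orbit of $g'=h\circ g$. The tangent space of $W^s(x_2)$ at
$x$ is unchanged, while that of $W^u(x_1)$ is replaced by its image under
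$Dh(x)$. As $n=2$, we can choose $h$ so that the intersection at $x$ is
transverse.

Fix $\eta>0$ much smaller than $\theta$, and $l$ such that
\[
g^{-l}(x)\in W^u_{\eta/2}(g^{-l}(x_1)),\qquad
g^{l}(x)\in W^s_{\eta/2}(g^{l}(x_2)).
\]
For $g''$ close to $g'$, transversality gives a point $x''$ close to $x$
whose iterates at times $-l$ and $l$ lie in the local manifolds of size
$\eta$ of the continuations of $g^{-l}(x_1)$ and $g^l(x_2)$. The orbits of
these continuations are uniformly close to the original ones. Hence the
$g''$-orbit of $x''$ is $\theta$-close to $O(x)$. This shows that
$g'\in\inte\mathcal A_{\mathcal P}$, and $g'$ can be taken arbitrarily
close to $g$.
\end{proof}

{\flushleft{\bf Proof of Theorem \ref{thm-surf}: }}
Let $f$ be Axiom A without cycles and satisfy Lemma \ref{lem-baire}. Given
$\epsilon>0$, fix a finite cover of $M$ by basis balls of diameter less
than $\epsilon$. For an orbit $O$ of any map, let $\mathcal P(O)$ be the
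family of balls of the cover that meet $O$. These balls cover $\cl O$.
Moreover, every orbit as in the definition of
$\mathcal A_{\mathcal P(O)}$ is $\epsilon$-close to $O$.

The cover has finitely many subfamilies $\mathcal P$. So $f$ has a
neighborhood $\mathcal V$, made of Axiom A maps without cycles, such that
$\mathcal V\subseteq\mathcal A_{\mathcal P}$ whenever
$f\in\mathcal A_{\mathcal P}$, and
$\mathcal V\cap\cl(\inte\mathcal A_{\mathcal P})=\emptyset$ otherwise.

Let $g\in\mathcal V$. If $O$ is an orbit of $f$, then
$f\in\mathcal A_{\mathcal P(O)}$, and hence
$g\in\mathcal A_{\mathcal P(O)}$. If $O$ is an orbit of $g$, then
$g\in\cl(\inte\mathcal A_{\mathcal P(O)})$ by Lemma \ref{lem-transv}, and
hence $f\in\mathcal A_{\mathcal P(O)}$. Thus $f$ and $g$ are
$\epsilon$-orbit equivalent.
\qed
\bigskip

By Ma\~n\'e \cite{Man82}, a $C^1$ generic surface diffeomorphism with
finitely many sinks and sources is Axiom A without cycles. So, among $C^1$
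generic diffeomorphisms with finitely many homoclinic classes, Zeeman's
conjecture is true on surfaces and false on every manifold of higher
dimension. The remaining $C^1$ surface case would follow from Theorem
\ref{thm-surf} and Smale's conjecture that Axiom A is $C^1$ dense on
surfaces.

Our argument uses both ends of an orbit, through Lemma \ref{lem-ends}. It
does not decide whether the version of the conjecture for positive orbits
is true.

\end{document}
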